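\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\de}{\partial}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Frobenius submanifolds of Hurwitz spaces\\ and mirror symmetry for elliptic Weyl groups}
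\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which indecomposable semi-simple Frobenius manifolds are linear submanifolds of Hurwitz spaces, and so have a Landau--Ginzburg superpotential on a compact curve. This happens exactly when the grading operator is diagonalisable with spectrum in $[-1/2,1/2]$ and the reflection monodromy is finite modulo the radical. We deduce a uniform mirror theorem for the Saito--Satake Frobenius manifolds of Jacobi groups, including the elliptic Weyl groups of types $F_4$, $E_6$, $E_7$ and $E_8$. The mirror is an explicit cover of an elliptic curve, cut out by a product of theta functions. As applications we express the flat invariants as residues and periods, and we show that the simple and simple elliptic singularities are the only quasi-homogeneous singularities with a mirror of this kind.
\end{abstract}

\maketitle
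\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The most accessible semi-simple Frobenius manifolds are those constructed by Dubrovin on Hurwitz spaces \cite[Lecture~5]{Du1}. Their points are meromorphic functions $\lambda$ on compact Riemann surfaces, and their metric, product and flat coordinates are residues and periods. These formulas are inherited by every submanifold which is closed under the Frobenius operations and is affine-linear in flat coordinates. An identification of a given Frobenius manifold with such a submanifold is a mirror theorem with a one-dimensional algebraic B-model.

Theorems of this kind have been obtained one family at a time. For exceptional finite Weyl groups, one-dimensional superpotentials appear in \cite{EY,LW}. For extended affine Weyl groups they were constructed in \cite{DZ} in type $A$, in \cite{DSZZ} in the other classical types, and in \cite{BvG} in all types. The next family consists of the elliptic Weyl groups, or Jacobi groups. Dubrovin and Bertola \cite{Du1,Be} identified two classical series with spaces of elliptic functions, and Bertola also treated $G_2$. In the other exceptional types the Frobenius structure is due to Saito and Satake \cite{Sa2,Sat}, and to our knowledge no realisation in a Hurwitz space was available.

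There is also a general construction. Dubrovin \cite{Du2} attaches a superpotential to a semi-simple Frobenius manifold by inverting a period, but the resulting Riemann surface need not be algebraic. Its global properties were studied in \cite{DNOPS}, and Milanov \cite{Mi} used the associated Galois cover for simple singularities, whose monodromy is finite. The monodromy of an elliptic Weyl group is infinite. In this paper we give a necessary and sufficient condition for a linear Hurwitz realisation to exist, and use it to settle the exceptional elliptic cases.

\subsection{Main results}

\subsubsection{The linear submanifolds of Hurwitz spaces}
Let $\cM$ be a semi-simple Frobenius manifold with grading operator $\cV$. Its vanishing periods span a quadratic space. We write $V$ for the quotient of this space by its radical, and $W(\cM)\subset \mathrm{O}(V)$ for the group generated by the monodromy reflections. We call $\cM$ \emph{indecomposable} if $V$ is an irreducible representation. Hurwitz Frobenius manifolds are understood to include Shramchenko's deformations \cite{Sh}, in which the $a$-cycles may have complex coefficients.

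\begin{thm}[= Theorem~\ref{thm:crit}]
An indecomposable semi-simple Frobenius manifold $\cM$ is locally a linear submanifold of a Hurwitz Frobenius manifold if and only if $W(\cM)$ is finite and $\cV$ is diagonalisable with eigenvalues in $[-1/2,1/2]$.
\end{thm}

\subsubsection{Mirror symmetry for elliptic Weyl groups}
Let $\RR$ be one of $G_2$, $B_3$, $D_4$, $F_4$, $E_6$, $E_7$, $E_8$. These are the root systems whose largest dual Kac label occurs only once, which is the hypothesis of the Saito--Satake construction. Let $\cM_\RR$ be the resulting Frobenius manifold, and write $(u,x,\tau)$ for the flat coordinates of its intersection form.

\begin{thm}[= Theorem~\ref{thm:ell}]
For every non-zero weight $\omega$, the manifold $\cM_\RR$ is locally a linear submanifold of one of Dubrovin's undeformed Hurwitz Frobenius manifolds. The curve attached to a point $p$ is the smooth completion of
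\[
\Big\{(\lambda,\mu)\in\bbC\times \bbC/(\bbZ+\tau\bbZ)\ :\ \prod_{w\in W_\RR\,\omega}\vartheta\big(\mu-w(x(p-\lambda e))\,\big|\,\tau\big)=0\Big\}.
\]
The superpotential is $\lambda$, and the primary differential is a constant multiple of $\rd\mu$.
\end{thm}

For the smallest orbits the curves of types $F_4$, $E_6$, $E_7$, $E_8$ have genus $6$, $7$, $19$, $143$; see Table~\ref{tab}.

The proof has two steps. We first build a curve from an orbit of $W(\cM)$, and show that the components of a period vector differentiate to differentials of the second kind on it. We then prove that their cohomology classes span an isotropic subspace containing no non-zero holomorphic class. This selects the $a$-cycles, and expresses the differentials through the fundamental bidifferential. Linearity follows by evaluating this expression at the ramification points. No case distinction and no computation of flat coordinates is needed.

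Several ingredients come from earlier work. The use of periods is Dubrovin's \cite{Du2}, and curves attached to Weyl orbits are classical \cite{Ka}. Writing the curve as a characteristic polynomial in which one invariant is shifted by $\lambda$, and evaluating the metric through the trace form of the orbit, are techniques from \cite{BvG}. The necessity of our condition uses solutions of the period equations on a Hurwitz space, which are close to those of Korotkin and Shramchenko \cite{KS}.

\subsubsection{Application I: flat invariants}
The flat invariants of $\cM_\RR$ are linear combinations of $\tau$, residues at the poles of $\lambda$, and $a$-periods of $\lambda\,\rd\mu$ (Corollary~\ref{cor:flat}).

\subsubsection{Application II: singularities}
The Frobenius manifold of a quasi-homogeneous isolated hypersurface singularity has a linear Hurwitz realisation if and only if the singularity is simple or simple elliptic (Corollary~\ref{cor:sing}).

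Our criterion concerns linear submanifolds only. We make no claim about natural submanifolds in the sense of Strachan \cite{St} which are flat without being totally geodesic.

\subsection{Organisation of the paper}
Section~\ref{sec:frob} recalls periods of Frobenius manifolds and the Saito--Satake structure. In Section~\ref{sec:LG} we state the criterion and construct the curves. The mirror theorems are proved in Section~\ref{sec:mirror}, and the applications in Section~\ref{sec:app}.

\section{Frobenius manifolds and their periods}\label{sec:frob}

\subsection{Generalities on Frobenius manifolds}
The facts in this subsection and the next are from \cite[Lectures~3 and~5]{Du2}. Let $(\cM,\cdot,\eta,e,E)$ be a Frobenius manifold of dimension $n$ and charge $d$. We work near a point where the eigenvalues $u_1,\dots,u_n$ of $E\cdot$ are distinct. They are local coordinates, the fields $\de_i=\de/\de u_i$ are the primitive idempotents, and
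\[
e=\sum_i\de_i,\qquad E=\sum_i u_i\de_i,\qquad \eta=\sum_i h_i^2\,\rd u_i^2 .
\]
The rotation coefficients $\beta_{ij}=h_j^{-1}\de_jh_i$, $i\ne j$, are symmetric. In the orthonormal frame $f_i=h_i^{-1}\de_i$ the Levi-Civita connection is determined by
\begin{equation}\label{eq:LC}
\nabla_{\de_j}f_i=\beta_{ij}f_j\quad(j\neq i),\qquad \nabla_ef_i=0 .
\end{equation}
The grading operator $\cV=\frac{2-d}{2}-\nabla E$ is parallel and skew-adjoint. In this frame it has entries $\cV_{ij}=(u_j-u_i)\beta_{ij}$, and $\cV e=-\frac d2e$.

\subsection{Periods and the reflection group}
A \emph{period vector} is a vector field $\Psi=\sum_i\Psi_if_i$, depending on a parameter $\lambda$, such that
\begin{equation}\label{eq:per1}
\de_j\Psi_i=\beta_{ij}\Psi_j\quad(j\ne i),\qquad (e+\de_\lambda)\Psi_i=0,\qquad \big(E+\lambda\de_\lambda+\tfrac12\big)\Psi_i=0 .
\end{equation}
By \eqref{eq:LC}, these equations are equivalent to
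\begin{equation}\label{eq:per2}
\nabla_X\Psi=-X\cdot\de_\lambda\Psi\quad\text{for all }X,\qquad (E\cdot-\lambda)\,\de_\lambda\Psi=\big(\tfrac12+\cV\big)\Psi .
\end{equation}
The solutions form a local system $\cS$ of rank $n$ on the complement of the divisors $\lambda=u_i$. It carries the constant non-degenerate symmetric form
\[
\langle\Psi,\Psi'\rangle=\sum_i(\lambda-u_i)\Psi_i\Psi'_i .
\]
Let $\gamma=\sum_i u_i^{-1}h_i^2\rd u_i^2$ be the intersection form, and let $p-\lambda e$ denote the flow of $p$ along $-e$ for time $\lambda$. The $\eta$-gradients of the functions $p\mapsto y(p-\lambda e)$, where $y$ runs over flat coordinates of $\gamma$, form a basis of $\cS$. On these, $\langle\, ,\rangle$ is the negative of the cotangent metric $\gamma^*$.

The second equation in \eqref{eq:per2} is Fuchsian in $\lambda$. Its residue at $u_i$ has rank one and non-zero eigenvalue $-1/2$. Put $z=\sqrt{\lambda-u_i}$. There is a solution $b_i$, odd in $z$, with
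\begin{equation}\label{eq:b}
(b_i)_i=z^{-1}+O(z),\qquad (b_i)_j=-2\beta_{ij}\,z+O(z^3)\quad(j\ne i).
\end{equation}
The second expansion follows from the first and from $\de_i(b_i)_j=\beta_{ij}(b_i)_i$. We have $\langle b_i,b_i\rangle=1$, and every solution has the form
\begin{equation}\label{eq:dec}
\Psi=\langle\Psi,b_i\rangle\,b_i+(\text{a solution holomorphic at }\lambda=u_i).
\end{equation}
The local monodromy is therefore the reflection $r_i\Psi=\Psi-2\langle\Psi,b_i\rangle b_i$.

\begin{defn}
Continue $b_1,\dots,b_n$ to a base point along a distinguished system of paths, and let $Q$ be their span. Put $V=Q/(Q\cap Q^\perp)$, and let $W(\cM)\subset\mathrm O(V)$ be the group generated by the $r_i$. We say that $\cM$ is \emph{indecomposable} if $W(\cM)$ acts irreducibly on $V$.
\end{defn}

The space $Q^\perp$ consists of the monodromy-invariant solutions. The matrix $(2\langle b_i,b_j\rangle)$ is the symmetrised Stokes matrix $S+S^T$, so $W(\cM)$ can be read off from $S$.

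\subsection{Frobenius manifolds from elliptic Weyl groups}\label{sec:ell}
Let $\RR$ be an irreducible root system of rank $l$, with Weyl group $W_\RR$ and complex Cartan subalgebra $\fh$. Normalise the invariant form so that long roots have square length $2$. The \emph{Jacobi group} $\widetilde W_\RR$ acts on $\bbE=\bbC\times\fh\times\bbH\ni(u,x,\tau)$. It is generated by $W_\RR$, by $u\mapsto u+1$, and by
\begin{equation}\label{eq:jac}
(u,x,\tau)\mapsto(u,x+\nu,\tau),\qquad (u,x,\tau)\mapsto\big(u-(\nu,x)-\tfrac\tau2(\nu,\nu),\,x+\tau\nu,\,\tau\big)
\end{equation}
for $\nu$ in the coroot lattice. This is the centrally extended Weyl group of the elliptic root system $\RR^{(1,1)}$. It preserves the metric $(\rd x,\rd x)+2\,\rd u\,\rd\tau$.

A function on $\bbE$ has \emph{level} $k$ if it is $\exp(-2\pi\ri ku)$ times a function of $(x,\tau)$. Let $a_0,\dots,a_l$ be the dual Kac labels, and let $m$ be the largest of them.

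\begin{thm}[Looijenga, Saito, Satake \cite{Lo,Sa2,Sat}]\label{thm:SS}
Suppose that $a_i=m$ for exactly one index $i=*$. There are holomorphic $\widetilde W_\RR$-invariant functions $t_i$ of level $a_i$ such that $(\tau,t_0,\dots,t_l)$ identifies $\bbE/\widetilde W_\RR$ with $\bbH\times(\bbC^{l+1}\setminus0)$. They can be chosen to be flat coordinates of a generically semi-simple Frobenius structure $\cM_\RR$ of charge one on $\bbH\times\bbC^{l+1}$, with
\[
e=\frac{\de}{\de t_*},\qquad E=\sum_i\frac{a_i}{m}\,t_i\frac{\de}{\de t_i},\qquad \gamma=(\rd x,\rd x)+2\,\rd u\,\rd\tau .
\]
\end{thm}

\section{Landau--Ginzburg superpotentials from reflection groups}\label{sec:LG}

\subsection{Hurwitz Frobenius manifolds}
Let $\lambda:C\to\bbP^1$ be a connected cover whose finite ramification points $P_1,\dots,P_N$ are simple. Its deformations with fixed profile over $\infty$ form a smooth germ $H$, with coordinates $v_k=\lambda(P_k)$. We do not require the $v_k$ to be distinct. A differential is evaluated at $P_k$ by dividing it by $\rd z_k$, where $z_k=\sqrt{\lambda-v_k}$. Derivatives in the $v_k$ are taken at constant $\lambda$.

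Fix a locally constant Lagrangian subspace $\Lambda\subset H^1(C,\bbC)$ complementary to $H^{1,0}(C)$. A differential of the second kind whose class lies in $\Lambda$ is determined by its polar parts. Let $B$ be the symmetric bidifferential whose only singularity is a double pole of biresidue one on the diagonal, and whose class in each variable lies in $\Lambda$. Put
\[
\beta^H_{kj}=\tfrac12B(P_k,P_j),\qquad \cV^H_{kj}=(v_j-v_k)\beta^H_{kj}\qquad(k\ne j),\qquad \cV^H_{kk}=0.
\]
On the trivial bundle over $H$ with orthonormal frame $F_1,\dots,F_N$, define a connection $\nabla^H$ by \eqref{eq:LC}, with $\beta^H$ in place of $\beta$. We use the following results of Dubrovin \cite[Lecture~5]{Du1}, in the formulation of \cite{KK,Sh}.

\begin{thm}\label{thm:Hur}
\begin{enumerate}
\item The Rauch formula $\de_{v_k}B(P,P')=\frac12B(P,P_k)B(P',P_k)$ holds. The connection $\nabla^H$ is flat. The operator $\cV^H$ is parallel and diagonalisable, with eigenvalues in $[-1/2,1/2]$.
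\item The map $\phi\mapsto 2^{-1/2}\sum_k\phi(P_k)F_k$ identifies the $N$-dimensional span of the primary differentials with the space of parallel sections.
\item If this section is an eigenvector of $\cV^H$ with no zero component, then
\begin{equation}\label{eq:etaH}
\eta^H=\sum_k\Res_{P_k}\frac{\phi^2}{\rd\lambda}\;\rd v_k^2=\frac12\sum_k\phi(P_k)^2\,\rd v_k^2
\end{equation}
defines a Frobenius structure $\cH$ on $H$, with canonical coordinates $v_k$ and rotation coefficients $\beta^H_{kj}$.
\end{enumerate}
\end{thm}

We call $\cH$ a \emph{Hurwitz Frobenius manifold}, with superpotential $\lambda$ and primary differential $\phi$. It is \emph{undeformed} if $\Lambda$ is the annihilator of the $a$-cycles of an integral symplectic basis. This is Dubrovin's case; general $\Lambda$ gives the deformations of \cite{Sh}. Of the five types of primary differential we shall need only one explicitly, namely the holomorphic differentials with constant $a$-periods.

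\begin{defn}
A \emph{linear embedding} $\iota:\cM\to\cH$ is an immersion of germs which respects the metric, product, unit and Euler field, and is totally geodesic. The last condition means that $\iota$ is affine-linear in flat coordinates.
\end{defn}

\begin{thm}\label{thm:crit}
Let $\cM$ be an indecomposable germ of a Frobenius manifold at a point with distinct canonical coordinates. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a linear embedding of $\cM$ in a Hurwitz Frobenius manifold.
\item[(b)] The group $W(\cM)$ is finite, and $\cV$ is diagonalisable with eigenvalues in $[-1/2,1/2]$.
\end{enumerate}
When (b) holds, every orbit of non-isotropic vectors in $V$ gives such an embedding, and the degree of the superpotential is the size of the orbit.
\end{thm}

\subsection{The curve of an orbit}\label{sec:curve}
Assume (b) for the rest of this section, and write $W=W(\cM)$. The monodromy of $V$ defines a connected Galois cover $Y\to\bbP^1$ with group $W$, branched over $u_1,\dots,u_n$ and possibly over $\infty$. Choose $\omega\in V$ with $\langle\omega,\omega\rangle\ne0$, and let $\Omega=W\omega$. By Schur's lemma and a comparison of traces,
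\[
\sum_{w\in\Omega}\langle w,v\rangle^2=\frac{|\Omega|\,\langle\omega,\omega\rangle}{\dim V}\,\langle v,v\rangle .
\]
We rescale $\omega$ so that the constant on the right is $2$. Put $C=Y/\mathrm{Stab}(\omega)$. The sheets of $\lambda:C\to\bbP^1$ are labelled by $\Omega$.

The ramification points of $C$ over $u_i$ are simple, and correspond to the pairs $\{w,r_iw\}$ with $\langle w,b_i\rangle\ne0$. Let $K_i$ be the set of their indices. For $k\in K_i$ put $c_k=\langle w,b_i\rangle$, where $w$ is the sheet on which $z_k=z$. The numbers $c_k$ are non-zero constants, and our normalisation gives
\begin{equation}\label{eq:norm}
\sum_{k\in K_i}c_k^2=1\qquad\text{for every }i .
\end{equation}

For $v\in V$ choose a lift $\Psi^v\in Q$, and put $\psi_i^v=\de_\lambda\Psi^v_i\,\rd\lambda$.

\begin{lem}\label{lem:second}
The elements of $Q^\perp$ are independent of $\lambda$. The forms $\psi^v_i$ are well-defined differentials of the second kind on $Y$, and $v\mapsto\psi_i^v$ is linear and $W$-equivariant. The form $\psi_i\coloneqq\psi_i^\omega$ descends to $C$. Its only poles are the points $P_k$ with $k\in K_i$, and
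\begin{equation}\label{eq:psi}
\psi_i=\big(-c_kz_k^{-2}+O(1)\big)\rd z_k\quad(k\in K_i),\qquad \psi_i(P_k)=-2\beta_{ij}c_k\quad(k\in K_j,\ j\ne i).
\end{equation}
\end{lem}

\begin{proof}
Choose a Hermitian norm for which $\frac12+\cV$ is self-adjoint. This operator is non-negative by (b). For large $\lambda$, equation \eqref{eq:per2} reads
\[
\lambda\de_\lambda\Psi=-\big(\tfrac12+\cV+O(\lambda^{-1})\big)\Psi .
\]
Along a ray, with $r=|\lambda|$, we obtain $\de_r\|\Psi\|^2\le \mathrm{const}\cdot r^{-2}\|\Psi\|^2$. Hence every solution is bounded near infinity in each sector. An element of $Q^\perp$ is entire by \eqref{eq:dec}, so it is constant in $\lambda$.

It follows that $\psi_i^v$ does not depend on the lift of $v$. It is therefore single-valued on $Y$, and linear and equivariant in $v$. It is meromorphic, since the system is Fuchsian. It has no pole over $\infty$, because its primitive is bounded there along rays. Its behaviour over the $u_j$ is given by \eqref{eq:b} and \eqref{eq:dec}, which show that there are no residues and yield \eqref{eq:psi}.
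\end{proof}

Let $J\subset H^1(C,\bbC)$ be the span of the classes $[\psi_1],\dots,[\psi_n]$.

\begin{lem}\label{lem:J}
The subspace $J$ is locally constant over $\cM$, it is isotropic, and $J\cap H^{1,0}(C)=0$.
\end{lem}

\begin{proof}
Continuation along a cycle $\delta$ on $C$ changes $\Psi^\omega$ by an element $\kappa(\delta)\in Q\cap Q^\perp$. This defines a linear map $\kappa:H_1(C,\bbC)\to Q^\perp$, which is locally constant because $\cS$ is a local system. The periods of $\psi_i$ are the components $\kappa(\delta)_i$. Thus $J$ is the annihilator of $\ker\kappa$, and is locally constant.

Up to a universal factor, the cup product of $[\psi_i]$ and $[\psi_j]$ is the sum of the residues of $\Psi^\omega_i\psi_j$. For $i\ne j$, equations \eqref{eq:psi} and \eqref{eq:norm} show that this sum is
\[
\sum_{k\in K_j}2\beta_{ij}c_k^2-\sum_{k\in K_i}2\beta_{ij}c_k^2=0 .
\]
So $J$ is isotropic.

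Finally, suppose that $\sum_i\xi_i[\psi_i]=[\sigma]$, where $\sigma$ is holomorphic. The vectors $v$ for which $\sum_i\xi_i[\psi^v_i]\in H^{1,0}(Y)$ form a $W$-stable subspace containing $\omega$, and hence form all of $V$. We get an equivariant linear map $v\mapsto\sigma^v$ to the holomorphic differentials on $Y$, with $\sigma^\omega=\sigma$. Consider a point of $Y$ over $u_i$ with inertia generated by $r_i$. If $r_iv=v$, then $\sigma^v$ is $r_i$-invariant and vanishes at this point. The value of $\sigma^v$ there is therefore $s_i\langle v,b_i\rangle$ for some scalar $s_i$. Consequently $\sigma(P_k)=s_ic_k$ for all $k\in K_i$.

Since $J$ is isotropic, $[\sigma]$ is orthogonal to $[\psi_i]$. By the residue formula for the cup product,
\[
0=\sum_{k\in K_i}c_k\,\sigma(P_k)=s_i .
\]
Thus $\sigma$ vanishes at every zero of $\rd\lambda$. Then $\sigma/\rd\lambda$ is a holomorphic function on $C$ which vanishes over $\infty$, and so $\sigma=0$.
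\end{proof}

\section{Mirror symmetry}\label{sec:mirror}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
\emph{(b) implies (a).} At the base point, the image of $H^{1,0}\cap J^\perp$ in the symplectic space $J^\perp/J$ is Lagrangian. Choose a complementary Lagrangian, and let $\Lambda\supset J$ be its preimage. By Lemma~\ref{lem:J}, $\Lambda$ is a Lagrangian complement of $H^{1,0}$, and its locally constant extension contains $J$ along $\cM$. Use $\Lambda$ to define $B$.

The family of covers of Section~\ref{sec:curve} gives an immersion $\iota:\cM\to H$, with $v_k=u_i$ for $k\in K_i$. The two sides of
\begin{equation}\label{eq:key}
\psi_i=-\sum_{k\in K_i}c_k\,B(\,\cdot\,,P_k)
\end{equation}
have the same polar parts, and their classes lie in $\Lambda$. They are therefore equal. Evaluate \eqref{eq:key} at $P_s$, where $s\in K_j$ and $j\ne i$. By \eqref{eq:psi},
\begin{equation}\label{eq:rot}
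\sum_{k\in K_i}\beta^H_{sk}\,c_k=\beta_{ij}\,c_s .
\end{equation}

Define a bundle map by $T(f_i)=\sum_{k\in K_i}c_kF_k$. It is isometric by \eqref{eq:norm}. We have $\iota_*\de_j=\sum_{s\in K_j}\de_{v_s}$, and the $c_k$ are constant. So \eqref{eq:rot} gives
\[
\nabla^H_{\iota_*\de_j}T(f_i)=\beta_{ij}\,T(f_j)\quad(j\ne i),\qquad \nabla^H_{\iota_*e}T(f_i)=0,\qquad \cV^HT=T\cV .
\]
Comparing with \eqref{eq:LC}, we see that $T$ intertwines the connections.

In particular $T(e)=\sum_i\sum_{k\in K_i}h_ic_kF_k$ is parallel along $\iota$. It is an eigenvector of $\cV^H$ with no zero component. Extend it to a parallel section on $H$. By Theorem~\ref{thm:Hur} this section defines a Hurwitz Frobenius manifold $\cH$, whose primary differential satisfies
\begin{equation}\label{eq:phi}
\phi(P_k)=\sqrt2\,h_ic_k\qquad(k\in K_i)
\end{equation}
along $\cM$. In $\cH$ we then have $\de_{v_k}=h_ic_kF_k$ along $\cM$, and so $\iota_*=T$. Hence $\iota$ is isometric and totally geodesic. It respects the product, unit and Euler field because $v_k=u_i$ for $k\in K_i$.

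\emph{(a) implies (b).} The two manifolds have the same charge, and $\cV$ is the restriction of $\cV^H$ to $T\cM$. The condition on $\cV$ follows from Theorem~\ref{thm:Hur}(1).

The vectors $\iota_*\de_i$ are non-zero orthogonal idempotents with sum $e$. Hence $\iota_*\de_i=\sum_{k\in K_i}\de_{v_k}$ for a partition $\{K_i\}$ of $\{1,\dots,N\}$. Comparison of the Euler fields gives $v_k=u_i$ for $k\in K_i$. Fix a pole $\infty_0$ of $\lambda$. For $P\in C$ put
\[
\Phi^P=\sum_k\Big(\int_{\infty_0}^PB(\,\cdot\,,P_k)\Big)F_k ,
\]
regarded as a function of $v_1,\dots,v_N$ and $\lambda=\lambda(P)$. This satisfies \eqref{eq:per1} on $\cH$. Indeed, the first equation is the Rauch formula. The other two hold because $B$ is unchanged by affine transformations of $\lambda$, while $z_k$ has degree $1/2$.

Let $\pi$ be the orthogonal projection of $T\cH|_\cM$ onto $T\cM$. It is parallel along $\cM$, since $\iota$ is totally geodesic. It commutes with $\cV^H$ and with multiplication by vectors tangent to $\cM$, since these operators preserve $T\cM$ and are skew-adjoint or self-adjoint. By \eqref{eq:per2}, $\pi\Phi^P$ is a period vector of $\cM$.

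A change of integration path alters $\pi\Phi^P$ by a solution independent of $\lambda$, which lies in $Q^\perp$. As $P$ runs over a fibre of $\lambda$, we thus obtain a finite subset of $\cS/Q^\perp$ which the monodromy permutes. If $P$ and $P'$ come together at $P_k$, with $k\in K_i$, then $\pi(\Phi^P-\Phi^{P'})$ is odd in $z_k$, with leading term $-2z_k^{-1}\eta^H(F_k,f_i)f_i\neq0$. It is therefore a non-zero multiple of $b_i$. So the span of our finite set contains $(Q+Q^\perp)/Q^\perp\cong V$, and the monodromy acts on $V$ through a finite group.
\end{proof}

\subsection{Elliptic Weyl groups}
Let $\RR$ be as in Theorem~\ref{thm:SS}. Let $\omega$ be a non-zero weight, and put $\Omega=W_\RR\,\omega$. Then
\begin{equation}\label{eq:c}
\sum_{w\in\Omega}w=0,\qquad \sum_{w\in\Omega}w(x)^2=c_\omega\,(x,x),\qquad c_\omega\coloneqq\frac{|\Omega|\,(\omega,\omega)}{l}.
\end{equation}
Evaluation at a short coroot shows that $c_\omega$ is an integer. Let $\vartheta$ be the odd Jacobi theta function, with simple zeros at $\bbZ+\tau\bbZ$. By its quasi-periodicity and \eqref{eq:c}, the function
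\begin{equation}\label{eq:P}
\cP_\omega(\mu,\tau;t_0,\dots,t_l)\coloneqq\exp(-2\pi\ri\,c_\omega u)\prod_{w\in\Omega}\vartheta\big(\mu-w(x)\,\big|\,\tau\big)
\end{equation}
is $\widetilde W_\RR$-invariant of level $c_\omega$. By Hartogs' theorem and homogeneity it is a polynomial in $t_0,\dots,t_l$ of weighted degree $c_\omega$.

\begin{thm}\label{thm:ell}
Let $p=(\tau,t)\in\cM_\RR$ have distinct canonical coordinates. The equation
\begin{equation}\label{eq:curve}
\cP_\omega(\mu,\tau;t_0,\dots,t_*-\lambda,\dots,t_l)=0
\end{equation}
defines a reduced irreducible curve in $\bbC\times\bbC/(\bbZ+\tau\bbZ)$. Let $C_p$ be its smooth completion. Then $p\mapsto(C_p,\lambda)$ is locally a linear embedding of $\cM_\RR$ in an undeformed Hurwitz Frobenius manifold, with primary differential $(-c_\omega)^{-1/2}\rd\mu$. In particular,
\begin{align*}
\eta(X,X')&=-\frac1{c_\omega}\sum_k\Res_{P_k}\frac{X(\lambda)\,X'(\lambda)}{\rd\lambda}\,\rd\mu^2,\\
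\eta(X\cdot X',X'')&=-\frac1{c_\omega}\sum_k\Res_{P_k}\frac{X(\lambda)\,X'(\lambda)\,X''(\lambda)}{\rd\lambda}\,\rd\mu^2,\\
\gamma(X,X')&=-\frac1{c_\omega}\sum_k\Res_{P_k}\frac{X(\lambda)\,X'(\lambda)}{\lambda\,\rd\lambda}\,\rd\mu^2,
\end{align*}
where $\lambda$ is differentiated at constant $\mu$, and the last formula holds off the discriminant.
\end{thm}

\begin{proof}
The operator $\cV$ is diagonal in the flat coordinates. Its eigenvalues are $\frac12$ and the numbers $\frac12-\frac{a_i}{m}$, all of which lie in $[-1/2,1/2]$.

We next identify $W(\cM_\RR)$. Fix $\tau$, and let $L_\tau$ be the quotient of $\bbC\times\fh$ by $u\mapsto u+1$ and the translations \eqref{eq:jac}. It is a connected Galois cover of $\bbC^{l+1}\setminus0$ with group $W_\RR$. It is branched where $\gamma^*$ degenerates, that is, along $\Delta\coloneqq\det(E\cdot)=0$. The polynomial $\Delta$ is monic in $t_*$, since $\Delta(p-\lambda e)=\prod_i(u_i-\lambda)$. The line $p-\lambda e$ meets $\Delta=0$ transversally. It also misses the origin, where all canonical coordinates coincide. By the Zariski--van Kampen theorem, loops in this line generate $\pi_1(\bbC^{l+1}\setminus\{\Delta=0\})$. The monodromy along the line therefore maps onto $W_\RR$.

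The space $\cS$ is spanned by the gradients of $u$, $\tau$ and the linear functions of $x$, evaluated at $p-\lambda e$. By \eqref{eq:jac}, the monodromy fixes the gradient of $u$ modulo the span $\cS'$ of the other gradients. Hence $Q\subset\cS'$. The radical of $\cS'$ is spanned by $\operatorname{grad}\tau$, and the quotient is $\fh^*$ with the form $-(\, ,)$. The $r_i$ generate $W_\RR$ on this quotient, so $Q$ maps onto it. Therefore $V=\fh^*$ and $W(\cM_\RR)=W_\RR$. Thus $\cM_\RR$ is indecomposable and satisfies (b). By \eqref{eq:c}, the normalised vector of Section~\ref{sec:curve} is $\epsilon\omega$, with $\epsilon^2=-2/c_\omega$.

The curve $Y$ is the completion of the preimage of the line in $L_\tau$. The function $\mu=\omega(x)$ descends to a map from $C$ to $\bbC/(\bbZ+\tau\bbZ)$. It is algebraic, so it extends over the poles of $\lambda$, and $\rd\mu$ is holomorphic. Write its periods as
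\[
\oint_\delta\rd\mu=A(\delta)+\tau A'(\delta),\qquad A,A'\in H^1(C,\bbZ).
\]
We may take $\Psi^{\epsilon\omega}=\epsilon\operatorname{grad}\mu$, where the gradient is taken at constant $\lambda$. Then $\kappa(\delta)=\epsilon A'(\delta)\operatorname{grad}\tau$, so that $J=\bbC A'$. Choose an integral symplectic basis whose $a$-cycles lie in the kernel of $A'$. Their annihilator $\Lambda$ contains $J$, and is complementary to $H^{1,0}$ because it is a real Lagrangian. The proof of Theorem~\ref{thm:crit} now gives a linear embedding in an undeformed $\cH$.

The $a$-periods of $\rd\mu$ are integers. So $\rd\mu$ is the restriction to $\cM_\RR$ of a holomorphic primary differential. Since $\mu$ is a function of $p-\lambda e$, we have $\epsilon\,\rd\mu=-\eta(\Psi^{\epsilon\omega},e)\,\rd\lambda$. By \eqref{eq:b} and \eqref{eq:dec},
\[
\epsilon\,\rd\mu(P_k)=-2h_ic_k\qquad(k\in K_i).
\]
Comparison with \eqref{eq:phi} and Theorem~\ref{thm:Hur}(2) gives $\phi=-\epsilon\,\rd\mu/\sqrt2$. Hence $\phi^2=-\rd\mu^2/c_\omega$. The residue formulas follow from \eqref{eq:etaH}, because $X(\lambda)$ takes the value $X(u_i)$ at $P_k$ for $k\in K_i$.

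It remains to identify $C$ with $C_p$. By \eqref{eq:P}, the curve \eqref{eq:curve} is the image of $(\lambda,\mu)$, and its branches are $\mu=w(x)$ for $w\in\Omega$. If two branches coincided, a non-zero linear function of $x$ would be locally constant on $Y$. By irreducibility of $\fh^*$, so would all of them. This contradicts $\rd\mu(P_k)\neq0$. The branches are therefore distinct, and $(\lambda,\mu)$ is birational onto a reduced curve.
\end{proof}

\subsection{Examples}
Table~\ref{tab} describes the mirrors for the smallest orbits. In the column of poles, $k^j$ stands for $j$ poles of order $k$, and $N$ is the dimension of the ambient Hurwitz space.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$\RR$ & $\Omega$ & $c_\omega$ & $m$ & $\deg\mu$ & poles of $\lambda$ & $N$ & genus\\
\hline\hline
$G_2$ & $6$ short roots & $2$ & $2$ & $1$ & $2^3$ & $9$ & $1$\\
$B_3$ & $6$ short roots & $2$ & $2$ & $1$ & $2^3$ & $9$ & $1$\\
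$D_4$ & weights of $\mathbf 8$ & $2$ & $2$ & $1$ & $2^4$ & $12$ & $1$\\
$F_4$ & $24$ short roots & $6$ & $3$ & $2$ & $3^8$ & $42$ & $6$\\
$E_6$ & weights of $\mathbf{27}$ & $6$ & $3$ & $2$ & $3^9$ & $48$ & $7$\\
$E_7$ & weights of $\mathbf{56}$ & $12$ & $4$ & $3$ & $4^{12}\,2^4$ & $108$ & $19$\\
$E_8$ & $240$ roots & $60$ & $6$ & $10$ & $6^{35}\,3^8\,2^3$ & $570$ & $143$\\
\hline
\end{tabular}
\medskip
\caption{Mirror curves of the Saito--Satake Frobenius manifolds.}\label{tab}
\end{table}

We explain the entries. The product \eqref{eq:P} is not identically zero in $\mu$ at any point of $\bbE$. This applies in particular over the $t_*$-axis. So $\cP_\omega$ has degree exactly $c_\omega/m$ in $t_*$, and this is $\deg\mu$.

There are $l+2$ finite branch points. For $D_4$, $E_6$, $E_7$, $E_8$, a reflection acts on $\Omega$ with $2$, $6$, $12$, $57$ transpositions respectively. This gives $N$. In the other types, note that $\Delta$ is, up to a unit, the product of $\vartheta(\alpha(x)|\tau)$ over all roots. It factors according to root length. The levels of the two factors are given by \eqref{eq:c}, and their degrees in $t_*$ are these levels divided by $m$. The numbers of long and short reflections are thus $(3,1)$ for $G_2$, $(4,1)$ for $B_3$, and $(4,2)$ for $F_4$. The corresponding numbers of transpositions are $(2,3)$, $(2,1)$ and $(6,9)$.

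By \eqref{eq:per2}, the monodromy $g_\infty\in W_\RR$ at infinity has eigenvalues $\exp(2\pi\ri a_i/m)$, $i\ne *$. It has order $m$ and fixes no non-zero vector. This determines the poles when $m$ is prime. The two remaining cases are treated below, and the genus then follows from the Riemann--Hurwitz formula.

\begin{example}[$\RR=E_7$]
By Carter's tables \cite{Ca}, the eigenvalues force $g_\infty$ to be a Coxeter element of $2A_3+A_1\subset D_6+A_1$. We have $\mathbf{56}=(\mathbf{12},\mathbf 2)+(\mathbf{32},\mathbf 1)$. The element $g_\infty^2$ changes the signs of four coordinates of $D_6$, and so it fixes $8$ weights. These form four orbits of length two. The other weights form twelve orbits of length four.
\end{example}

\begin{example}[$\RR=E_8$]
Here $g_\infty$ is a Coxeter element of $A_5+A_2+A_1$, again by \cite{Ca}. The roots outside this subsystem are the weights of $(\mathbf{20},\mathbf 1,\mathbf 2)$, of two representations of shape $(\mathbf{15},\mathbf 3,\mathbf 1)$, and of two of shape $(\mathbf 6,\mathbf 3,\mathbf 2)$. The element $g_\infty^2$ fixes the two roots of $A_1$ and four weights of $(\mathbf{20},\mathbf1,\mathbf2)$. The element $g_\infty^3$ fixes the six roots of $A_2$ and nine weights in each $(\mathbf{15},\mathbf3,\mathbf1)$. This gives three orbits of length two and eight of length three. The other $210$ roots form $35$ orbits of length six.
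\end{example}

\begin{example}[Dimension two]
Neither half of condition (b) implies the other. In dimension two, $\cV$ has eigenvalues $\pm d/2$, and $\langle b_1,b_2\rangle=\pm\sin(\pi d/2)$ by \cite[Lecture~4]{Du2}. An irrational $d\in(0,1)$ satisfies the spectral condition, but gives an infinite group. The value $d=7/3$ gives the Weyl group of $A_2$, but violates the spectral condition.
\end{example}

\section{Applications}\label{sec:app}

\subsection{Flat invariants}
Let $\infty_s$ be the poles of $\lambda$ on $C_p$, and let $n_s$ be their orders. Let $\delta_1,\dots,\delta_g$ be the $a$-cycles chosen in the proof of Theorem~\ref{thm:ell}.

\begin{cor}\label{cor:flat}
The span of $1,\tau,t_0,\dots,t_l$ equals the span of $1$, $\tau$ and the functions
\[
\Res_{\infty_s}\lambda^{k/n_s}\,\rd\mu\quad(1\le k\le n_s),\qquad \oint_{\delta_j}\lambda\,\rd\mu\quad(1\le j\le g).
\]
\end{cor}

\begin{proof}
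By \cite[Theorem~5.1]{Du1} and an integration by parts, the affine functions on $\cH$ are spanned by $1$, the displayed functions, the $b$-periods of $\rd\mu$, and the integrals of $\rd\mu$ between poles. Since $\iota$ is an affine immersion, their restrictions span the affine functions on $\cM_\RR$. The last two kinds are unchanged when $\lambda$ is rescaled. They are therefore annihilated by $E$, and so restrict to combinations of $1$ and $\tau$.
\end{proof}

Together with Theorem~\ref{thm:ell}, this expresses the flat coordinates and the third derivatives of the prepotential in terms of the single curve \eqref{eq:curve}.

\subsection{Singularities with a one-dimensional mirror}
Let $f$ be a quasi-homogeneous polynomial with an isolated critical point, of degree one for weights $q_i$. A homogeneous primitive form makes the base of its universal unfolding into a Frobenius manifold $\cM_f$ of charge $\hat c=\sum_i(1-2q_i)$. We use the following standard facts \cite{AGV,He,Sa1}.
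\begin{itemize}
\item The operator $\cV$ is diagonalisable, with real eigenvalues whose extremes are $\pm\hat c/2$.
\item The matrix $(2\langle b_i,b_j\rangle)$ is the symmetric intersection matrix of a distinguished basis of vanishing cycles, normalised to have diagonal entries $2$. Its graph is connected.
\item We have $\hat c\le1$ exactly when $f$ is simple or simple elliptic. In these cases the matrix is positive semi-definite.
\end{itemize}

\begin{cor}\label{cor:sing}
Near a point with distinct canonical coordinates, $\cM_f$ has a linear embedding in a Hurwitz Frobenius manifold if and only if $f$ is simple or simple elliptic. This holds for every homogeneous primitive form.
\end{cor}

\begin{proof}
The connectedness of the graph implies that $\cM_f$ is indecomposable. The spectral condition of Theorem~\ref{thm:crit} is $\hat c\le1$. When it holds, $W(\cM_f)$ preserves a positive definite lattice spanning $V$, and is therefore finite.
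\end{proof}

\end{document}
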